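\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}

\title{The correlation length of two-dimensional percolation\\ in a complex sector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For site percolation on the triangular lattice, we show that the exponential correlation length, in every direction and on both sides of $p=1/2$, extends holomorphically to a sector with vertex $1/2$, where it is equivalent to a pure power. On the subcritical side we obtain the Ornstein--Zernike asymptotics of the connectivity function, with a limiting amplitude, uniformly in the sector. We also show that all four near-critical power laws of Smirnov and Werner can be differentiated any number of times.
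\end{abstract}

{\bf MSC class.:} 60K35, 82B27, 82B43

\section{Introduction}

This paper sharpens the description of site percolation on the triangular lattice near its critical point. Its main subject is the exponential rate at which connections decay.

Colour the sites independently, blue with probability $p$ and yellow otherwise. Smirnov and Werner \cite{SW}, building on \cite{K87,LSW}, proved that the percolation probability $\theta$, the mean size $\chi$ of finite clusters and the two correlation lengths $\xi$, $\xi^*$ behave like $|p-1/2|^{a+o(1)}$, with $a=5/36$, $-43/18$, $-4/3$ and $-4/3$ respectively. Three other lines of work bear on this theorem.

\begin{itemize}
\item Garban, Pete and Schramm \cite{GPS13,GPS18} constructed the near-critical scaling limit, and Yao \cite{Y} proved the convergence of the near-critical loops. Duminil-Copin \cite{DC} used \cite{GPS18} to show that $\xi^*$ becomes isotropic. Du, Gao, Li and Zhuang \cite{DGLZ} proved that the critical four-arm probability is equivalent to a pure power, so that the correlation lengths are of order exactly $|p-1/2|^{-4/3}$.

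\item Away from the critical point, analyticity in $p$ was established by Kesten \cite{K81} for the subcritical $\chi$, by Georgakopoulos and Panagiotis \cite{GP} for $\theta$, and by Campanino, Chayes and Chayes \cite{CCC} for $\xi^*$. D'Alimonte and Gassmann \cite{DG} recently treated $\xi^*$ in all directions, for random-cluster models on $\Z^d$.

\item For fixed subcritical $p$, the Ornstein--Zernike form of the connectivity function is proved in \cite{CCC,CI}. D'Alimonte and Manolescu \cite{DM} obtained on the square lattice a version that holds up to multiplicative constants, uniformly in real $p<p_c$. They use renewal at the scale of the correlation length, and theirs is the work closest to ours.
\end{itemize}

We prove that $\xi^*$ is holomorphic and obeys an exact power law in a sector with vertex $1/2$. In the subcritical sector we give an asymptotic equivalent for the connectivity function at all distances much larger than $|\xi^*|$. Both results come from an exact renewal equation, valid for complex $p$, whose mass gap is uniform at the scale of the correlation length. The corresponding statements for $\theta$, $\chi$ and $\xi$ are softer, since they require only upper bounds off the real axis, and we obtain them along the way.

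Two limitations should be stated. Our equivalents for $\theta$ and $\chi$ contain a slowly varying factor coming from the critical one-arm probability, and we do not address whether it converges. Above $1/2$ we treat $\xi^*$, but not the prefactor of the connectivity function.

\section{Near-critical asymptotics}

The sites are the points of $\Z+e^{i\pi/3}\Z$. Let $\theta(p)$ be the probability that $0$ lies in an infinite blue cluster, and $\tau_p(x)$ the probability that $0$ and $x$ lie in the same finite blue cluster. Put
$$\chi(p)=\sum_x\tau_p(x),\qquad \xi(p)^2=\chi(p)^{-1}\sum_x|x|^2\tau_p(x).$$
For a unit vector $u$, define $\xi^*(p,u)$ by $\tau_p(x)=\exp\{-|x|/\xi^*(p,u)+o(|x|)\}$ as $x\to\infty$ at bounded distance from the ray $\R_+u$.

Let $\pi_p(R)$ be the probability of a blue path from $0$ to distance $R$. Write $\pi=\pi_{1/2}$ and
$$\ell(\eps)=\eps^{-5/36}\,\pi(\eps^{-4/3}).$$
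This function is slowly varying at $0$ (\cite{LSW,GPS13}; see Lemma \ref{real}).

\begin{theorem}[Power laws in a sector]\label{main}
There is a sector ${\cal S}=\{0<|\zeta|<\eps_0,\ |\arg\zeta|<\phi_0\}$ to which the following functions of $\zeta>0$ extend holomorphically. For some positive constants, as $\zeta\to0$ in $\cal S$:
\begin{itemize}
\item[(i)] $\theta(1/2+\zeta)\sim A_\theta\,\ell(|\zeta|)\,\zeta^{5/36}$;
\item[(ii)] $\chi(1/2\pm\zeta)\sim A_\chi^\pm\,\ell(|\zeta|)^2\,\zeta^{-43/18}$;
\item[(iii)] $\xi(1/2\pm\zeta)\sim A_\xi^\pm\,\zeta^{-4/3}$;
\item[(iv)] $\xi^*(1/2-\zeta,u)=2\,\xi^*(1/2+\zeta,u)\sim A_*\,\zeta^{-4/3}$, uniformly in $u$.
\end{itemize}
If $f$ is one of these functions and $a$ is its exponent, then for every $j\ge1$,
$$f^{(j)}(\zeta)\sim a(a-1)\cdots(a-j+1)\,\zeta^{-j}f(\zeta).$$
\end{theorem}

\begin{theorem}[Ornstein--Zernike law in a sector]\label{oz}
The sector can be chosen so that every $\tau_{1/2-\zeta}(x)$ is holomorphic in $\cal S$ and, for a constant $A>0$,
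$$\tau_{1/2-\zeta}(x)\sim A\,\theta(1/2+\zeta)^2\Big(\frac{|x|}{\xi^*}\Big)^{-1/2}e^{-|x|/\xi^*},\qquad \xi^*=\xi^*(1/2-\zeta,x/|x|),$$
when $\zeta\to0$ in $\cal S$ and $|x|\,|\zeta|^{4/3}\to\infty$, at arbitrary relative speeds.
\end{theorem}

In particular, the Taylor series of $\xi^*$ at $p$ has radius of convergence of order $|p-1/2|$, which is optimal. Near $1/2$, the functions $\xi^*$, $\xi$ and $\chi$ are strictly monotone and log-convex on each side, and $\theta$ is strictly concave.

Theorem \ref{main} reduces to two properties. Suppose that $g$ is regularly varying with index $a$, and that
\begin{itemize}
\item $f(\eps)\sim g(\eps)$ for real $\eps\to0$;
\item for some fixed $\delta>0$, $f$ extends holomorphically to each disc $|\zeta-\eps|<\delta\eps$ with $\eps$ small, and $|f|\le Cg(\eps)$ there.
\end{itemize}
Overlapping discs share a real interval, so the extensions agree and define $f$ in a sector. The functions $w\mapsto f(\eps w)/g(\eps)$ are locally bounded and tend to $w^a$ for $w>0$. By Vitali's theorem they converge locally uniformly, with all their derivatives. This gives the stated asymptotics in a smaller sector. We shall apply this to $\theta$, $\chi$, $\chi\xi^2$ and $1/\xi^*$. The limits $w^a$ do not vanish, so quotients and square roots may then be taken.

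The first property is a routine consequence of the scaling limit, and we check it below. The second is the subject of Sections \ref{piv} and \ref{mass}.

\subsection{Known estimates}

From now on $p$ is real and close to $1/2$, and
$$\eps=|p-1/2|,\qquad L=K\eps^{-4/3},$$
where $K$ is a large constant, fixed in Lemma \ref{peierls}. Constants $c,C,\delta$ never depend on $p$. The {\em minority colour} is blue if $p<1/2$ and yellow if $p>1/2$. We write $B(x,r)$ for a disc and $\lr$ for a blue connection, and $\pi_p(r,R)$ for the probability of a blue crossing of an annulus with radii $r<R$. Tile the plane by squares of side $L$, called {\em cells}. Two cells are adjacent if their closures meet.

We use the Harris and BK inequalities, planar duality and the following facts. The first three combine Kesten's theory \cite{K87,N,W} with the four-arm asymptotics $\mathrm{const}\cdot R^{-5/4}$ of \cite{DGLZ}.

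\begin{itemize}
\item[(F1)] RSW estimates hold for both colours up to any fixed multiple of $L$. For $1\le r<R\le L$, one has $\pi_p(R)\asymp\pi(R)\asymp\pi(2R)$ and $\pi_p(r,R)\asymp\pi(R)/\pi(r)$. The probability that two distinct blue clusters of the annulus cross it is at most $C(r/R)^{5/4}$.

\item[(F2)] For $R\le L$, $|\log(\pi_p(R)/\pi(R))|\le C\eps R^{3/4}$. This is Kesten's differential inequality for one arm, integrated in $p$.

\item[(F3)] An annulus with radii $r$ and $2r$ has a minority crossing with probability at most $C\exp(-cr\eps^{4/3})$.

\item[(F4)] For $p<1/2$, the function $m(x)=m_p(x)=|x|/\xi^*(p,x/|x|)$ is a norm, $\tau_p(x)\le e^{-m(x)}$, and $m(x)\asymp|x|/L$. By \cite[Theorem 1.1]{DC}, $m_p(u)/m_p(1)\to1$ uniformly in $|u|=1$ as $p\to1/2$.

\item[(F5)] Take finitely many pairs of sets at positive distance, each set being a disc or the complement of a disc, and dilate them by $L$. As $p\to1/2$ from either side, the joint law of the events that the two sets of a pair have a blue connection converges. The limit is rotation invariant and is not affected by moving the sets by $o(L)$. The same holds at $p=1/2$ as $L\to\infty$.
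\end{itemize}

The last fact is the scaling limit of \cite{GPS18}, in the loop form of \cite[Theorems 1.1 and 1.2]{Y}. As at criticality \cite{Ca}, these events are read from the oriented loops, and the half-plane three-arm and full-plane six-arm bounds make them continuity events. The normalisation by the four-arm probability may be replaced by a power, by \cite{DGLZ}.

For $p<1/2$ and cells $Q,Q'$ whose centres differ by $v$, we have
\begin{equation}\label{cell}
\Prob_p[Q\lr Q']\le Ce^{-m(v)}.
\end{equation}
Indeed, let $v$ be a site with $|v|\ge5L$ and put $q=\Prob_p[B(0,L)\lr B(v,L)]$. Gluing $n$ translates of this event with RSW circuits gives $(cq)^n\le e^{-nm(v)+o(n)}$. For smaller $v$ the bound is trivial.

\subsection{Real values of $p$}

\begin{lemma}\label{real}
The function $\pi$ is regularly varying with index $-5/48$. As $p\to1/2\pm$ and $x/L\to y\neq0$,
$$\tau_p(x)/\pi(L)^2\to G_\pm(|y|),$$
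with $G_\pm$ positive and continuous. As $p\to1/2+$, the ratio $\theta(p)/\pi(L)$ has a positive limit. As $p\to1/2-$, $Lm_p(u)$ tends to a constant $m_*>0$, uniformly in $|u|=1$.
\end{lemma}

\begin{proof}
We use the one-arm coupling of \cite{GPS13,Ca}. Let $r<R\le L$. Sample three configurations site by site from the same uniform variables. The first has law $\Prob_p$. The other two are conditioned on a blue path to distance $R$, from $0$ and from $B(0,r)$ respectively. By the Harris inequality, the first lies below the other two.

Reveal $B(0,r)$, and then the yellow clusters of the first configuration that are adjacent to it. Except with probability $C(r/R)^c$, this exploration is stopped inside $B(0,R)$ by a closed path that is blue in all three configurations. Reveal its interior. The two conditioned laws now coincide outside the path, and we let the samples agree there. Doing this around both $0$ and $x$, with $R\le|x|/3$, gives
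$$\left|\frac{\Prob_p[0\lr x]}{\pi_p(R)^2}-\frac{\Prob_p[B(0,r)\lr B(x,r)]}{\pi_p(r,R)^2}\right|\le C(r/R)^c.$$
Take $r=aL$ and $R=bL$. The second ratio converges by (F5), and $a$ is arbitrarily small, so the first ratio converges too.

The same argument applies to $\pi_p(L)/\pi_p(bL)$, to $\theta(p)/\pi_p(bL)$ and to $\Prob_p[0\lr\infty,\,x\lr\infty]/\pi_p(bL)^2$. Here (F3) lets us replace $\infty$ by the complement of a large disc. At $p=1/2$ the argument shows that $\pi$ is regularly varying, and \cite{LSW} gives the index. By (F2),
$$\frac{\pi_p(L)}{\pi(L)}=\frac{\pi_p(L)}{\pi_p(bL)}\,\frac{\pi(bL)}{\pi(L)}\,\big(1+O(b^{3/4})\big)$$
for every small $b$, so this ratio converges. Since $\tau_p(x)=\Prob_p[0\lr x]-\Prob_p[0\lr\infty,\,x\lr\infty]$, we obtain the limits for $\tau_p$ and $\theta$. They are positive by RSW and (F3). Continuity follows from the mode of convergence.

Finally let $p<1/2$ and $q=\pi_p(L,nL)$. By (\ref{cell}), $q\le Cn\exp\{-nL\min_u m_p(u)\}$. Conversely, cut a long path each time it reaches distance $nL$ from the centre of the cell of the previous cut. The BK inequality gives $e^{-(n+2)Lm_p(1)}\le Cnq$. By (F4), therefore,
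$$Lm_p(u)=-n^{-1}\log q+O(n^{-1}\log n)+o(1).$$
For each $n$, $q$ has a positive limit by (F5) and RSW, and the claim follows.
\end{proof}

The next relation is proved in \cite{CCGKS} along an axis of $\Z^2$. We recall why it holds here.

\begin{lemma}\label{dual}
For $p>1/2$, $\xi^*(p,u)=\xi^*(1-p,u)/2$.
\end{lemma}

\begin{proof}
Here $p$ is fixed and $m=m_{1-p}$. A finite cluster containing $0$ and $x$ is surrounded by a yellow circuit. This circuit meets the line through $0$ and $x$ on both sides of the segment $[0,x]$. Apply BK to its two arcs and sum over the two meeting points. This gives $\tau_p(x)=O(e^{-2m(x)})$.

For the converse, let $T$ be the $|x|^{1/2}$-neighbourhood of $[0,x]$. If $0$ and $x$ are connected to infinity but not to each other within $T$, then a yellow path joins the segment to $\partial T$. So they are connected in $T$ with probability at least $\theta(p)^2-o(1)$.

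Independently, build a yellow circuit around $T$ along a slightly larger rectangle. The short sides cost $e^{-o(|x|)}$. For the long sides, concatenate connections of a large fixed length, each confined to a bounded set. By the Harris inequality each long side costs $e^{-m(x)+o(|x|)}$.
\end{proof}

\section{Sets of pivotal sites}\label{piv}

For a function $f$ of the configuration, let $\nabla_yf$ be its value when $y$ is made blue minus its value when $y$ is made yellow. For a finite set $S$ put $\nabla_S=\prod_{y\in S}\nabla_y$. If $f$ is an indicator, then $|\nabla_Sf|\le2^{|S|}$.

We use a set $M$ of at most two {\em marked} sites. Put $d=\min(L,|x-x'|)$ if $M=\{x,x'\}$, and $d=L$ if $|M|\le1$.

\begin{proposition}\label{taylor}
Let $f$ be the indicator defining $\theta$, with $M=\{0\}$ and $x=0$, or the indicator defining $\tau(x)$ for some $x\ne0$, with $M=\{0,x\}$. For some $\delta>0$ and all complex $|z|\le\delta\eps$,
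$$\sum_S|z|^{|S|}\,\E_p|\nabla_Sf|\le C\pi(d)^{|M|}e^{-|x|/4L}.$$
For real $z$ in this disc, $\E_{p+z}[f]=\sum_Sz^{|S|}\E_p[\nabla_Sf]$.
\end{proposition}

This proves parts (i)--(iii) of Theorem \ref{main}. Indeed, regular variation gives $\pi(d)\le C\pi(L)(L/d)^{1/2}$. So $\theta$, $\chi$ and $\chi\xi^2$ extend to these discs, with bounds $C\pi(L)$, $CL^2\pi(L)^2$ and $CL^4\pi(L)^2$. (The term $\tau_p(0)=p-\theta(p)$ is negligible.) On the real line, they are equivalent to positive multiples of these bounds, by Lemma \ref{real} and dominated convergence.

We derive the proposition from two estimates, one below and one above the scale $L$. Both are used again in Section \ref{mass}. Let $X(Y)$ be the set of cells that meet $Y$. The {\em block} of a cell is its union with its eight neighbours. For a set $X$ of cells, $\hat X$ is the union of their blocks.

Let $E_M(S)$ be the event that the following holds for all annuli that avoid $S$ and have radii $8\le r\le R/2$:
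\begin{itemize}
\item if the centre is $y\in S\setminus M$ and $4R\le\min(L,\mathrm{dist}(y,M))$, then two distinct blue clusters of the annulus cross it;
\item if the centre is in $M$ and $4R\le d$, then a blue path crosses it.
\end{itemize}
This event depends only on $\hat X$, where $X=X(S\cup M)$.

\begin{lemma}\label{local}
For all small $\delta$ and all finite sets $X$ of cells,
$$\sum_{S:\,X(S\cup M)=X}(\delta\eps)^{|S|}\,\Prob_p[E_M(S)]\le C\pi(d)^{|M|}(C\delta)^{|X|-|M|},$$
with $C$ independent of $\delta$.
\end{lemma}

Call a cell {\em crossed} if a minority path joins it to a site at distance more than $L/2$ from it. For a cell $Q$, let $H_Q(X,N)$ be the following event. After the blocks of $Q$ and of the cells of $X$ are given the minority colour, there is a connected set of $N$ cells, containing $Q$ and $X$, of which at least $N/4$ are crossed. This event does not depend on $\hat X$.

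\begin{lemma}\label{peierls}
If $K$ is large enough, then for all small $\delta$,
$$\sum_X\delta^{|X|}\,\Prob_p[H_Q(X,N)]\le Ce^{-N/2}.$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{taylor}]
Suppose that $\nabla_Sf\ne0$. Let $X=X(S\cup M)$ and let $Q$ be the cell of $0$. Some recolouring of $S$ makes $f=1$. Also, each $y\in S\setminus M$ is pivotal after some recolouring of $S$. This means that two of the points of $M\cup\{\infty\}$ are then connected if and only if $y$ is blue. These two facts imply $E_M(S)$.

We claim that $H_Q(X,N)$ holds for some $N$, necessarily with $N\ge|x|/2L$. If $p<1/2$, make $S$ blue. The cluster of $0$ then contains $S\cup M$, and we take the cells that it meets.

If $p>1/2$, duality shows that each $y\in S\setminus M$ lies on a circuit that is yellow off $S$ and surrounds a marked site. When $|M|=2$, there is also a circuit that is yellow off $S$ and surrounds both marked sites. Consider the cells met by $M$ or by these circuits, and let $n$ be their number. After the recolouring in the definition of $H_Q$, they are all crossed. Add the $n$ consecutive cells to the right of each marked cell, and a chain of at most $n$ cells between the marked cells. The result is connected and has at most $4n$ cells, which proves the claim.

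The events $E_M(S)$ and $H_Q(X,N)$ are independent. By the two lemmas, for a small fixed $\delta$ the series is at most $C\pi(d)^{|M|}\sum_{N\ge|x|/2L}e^{-N/2}$.

For real $z$, the sum over $S\subset B(0,n)$ is the mean of $f$ when the parameter is $p+z$ in $B(0,n)$ and $p$ elsewhere. Now $f$ agrees with a function of the sites within distance $R+1$ of $0$, unless the cluster of $0$ is finite and leaves $B(0,R)$. By (F3) and monotonicity, the probability of that exception tends to $0$ as $R\to\infty$, uniformly in $n$. So we may let $n\to\infty$.
\end{proof}

\subsection{Below the correlation length}

The argument is related to the annulus structures of \cite{GPS10}. We build the annuli from nested nets, so that only a constant is lost per point.

\begin{proof}[Proof of Lemma \ref{local}]
Let $2^J\le L<2^{J+1}$ and $Y_0=Y=S\cup M$. For $1\le j\le J$, let $Y_j$ be a maximal subset of $Y_{j-1}$ with mutual distances at least $2^j$. Choose it to contain the first marked site, and also the second one as long as $2^j\le d$. The {\em level} $j(y)$ is the largest $j$ with $y\in Y_j$. Then:
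\begin{itemize}
\item[(a)] distinct points satisfy $|y-y'|\ge2^{\min(j(y),j(y'))}$;
\item[(b)] a point of level $j<J$ has a {\em parent} in $Y_{j+1}$ at distance less than $2^{j+1}$;
\item[(c)] every point of $Y$ is at distance less than $2^{j+1}$ from $Y_j$.
\end{itemize}
Moreover $\mathrm{dist}(y,M)\ge2^{j(y)-1}$ for unmarked $y$. This follows from (a), unless the second marked site has level at most $j(y)-2$. In that case it is within $2^{j(y)-1}$ of the first, and the triangle inequality applies.

Consider the rings $A(y,i)=\{v:2^i\le|v-y|<2^{i+1}\}$. For unmarked $y$ we take $3\le i\le j(y)-4$, and for marked $y$ we take $3\le i\le\log_2d-4$. In both cases $i\le j(y)-4$. Call a ring {\em spoiled} if some $y'\in Y$ satisfies $2^{i-1}\le|y'-y|\le2^{i+2}$.

Unspoiled rings avoid $S$, and they are pairwise disjoint. Indeed, suppose that $A(y,i)$ meets $A(y',i')$, with $y\ne y'$ and $i'\le i$. Then $|y-y'|<2^{i+2}$, so (a) forces $|y-y'|\ge2^{j(y')}\ge2^{i'+4}$. Hence $2^i\le|y-y'|+2^{i'+1}\le\frac98|y-y'|$, and $A(y,i)$ is spoiled.

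At most $5|Y|$ rings are spoiled. To see this, let $y'$ spoil $A(y,i)$, and use (c) to choose $y''\in Y_{i-2}$ with $|y''-y'|<2^{i-1}$. Then $0<|y''-y|<2^{i+3}$, so $i-2\le j(y'')\le i+2$ by (a). Given $y''$, there are thus five possible values of $i$. For each of them there is at most one $y$, because $y\in Y_{i+4}$.

Merge consecutive unspoiled rings with the same centre. This gives at most $6|Y|$ disjoint annuli to which the definition of $E_M(S)$ applies. By independence and (F1),
$$\Prob_p[E_M(S)]\le C\pi(d)^{|M|}\prod_{y\in S\setminus M}C2^{-5j(y)/4}.$$

We first sum with a small fixed $\delta_0$ in place of $\delta$. Give an unmarked point of level $j$ the weight $w_j=C\delta_0\eps2^{-5j/4}$. The parent relation makes $Y$ a forest, whose roots we take to be the marked sites and the points of level $J$. Let $Z_j$ be the total weight of all possible families of descendants of a given point of level $j$. By (b),
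$$Z_j\le\prod_{i<j}(1+w_iZ_i)^{C4^i}.$$
Since $\sum_{i\le J}4^iw_i\le C\delta_0\eps L^{3/4}\le C\delta_0$, induction gives $Z_j\le e$ when $\delta_0$ is small.

The unmarked roots lie among $CL^2|X|$ sites. With their descendants they contribute at most $(1+ew_J)^{CL^2|X|}\le e^{|X|}$. The marked roots and the choice of $S\cap M$ contribute a constant. So the sum is at most $C\pi(d)^{|M|}e^{|X|}$. Finally $|S|\ge|X|-|M|$, so passing to $\delta\le\delta_0$ multiplies the bound by $(\delta/\delta_0)^{|X|-|M|}$.
\end{proof}

\subsection{Above the correlation length}

We need a counting bound. Consider unordered lists of $j$ cells, repetitions allowed, that lie in some connected set of at most $N$ cells containing $Q$. For every $\eta\in(0,1]$, their number is at most
\begin{equation}\label{count}
e^{\eta N}(C/\eta^2)^j .
\end{equation}
Indeed, a tour around a spanning tree, started at $Q$, orders the list so that the successive increments have total sup-norm at most $2N$. It remains to note that $\sum_{v\in\Z^2}e^{-\eta\|v\|_\infty/2}\le C/\eta^2$.

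\begin{proof}[Proof of Lemma \ref{peierls}]
Whether a cell is crossed depends only on its block. By (F3), the probability of this event is at most some $\eta_0$ that is small when $K$ is large. There are at most $22^N$ connected sets of $N$ cells containing $Q$. The recolouring affects the blocks of at most $25(|X|+1)$ cells. Among the other crossed cells, at least one ninth have disjoint blocks. Hence
$$\Prob_p[H_Q(X,N)]\le44^N\eta_0^{N/36-3(|X|+1)}\le C^{|X|+1}e^{-N},$$
once $K$ is fixed so that $44\eta_0^{1/36}\le e^{-1}$. Now sum over $X$, using (\ref{count}) with $\eta=1/2$.
\end{proof}

\section{The correlation length}\label{mass}

Upper bounds on $\tau_{p+z}(x)$ are not enough for $\xi^*$. One must control its logarithm, and so exclude zeros, for arbitrarily large $x$. We do this with a renewal equation.

By Lemma \ref{dual} and lattice symmetry, we may assume that $p<1/2$ and $|\arg u|\le\pi/6$. All constants will be uniform in $u$. Let
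$${\cal K}=\{t\in\R^2:\ t\cdot v\le m(v)\hbox{ for all }v\},$$
and choose $t\in\cal K$ with $t\cdot u=m(u)$. Lemma \ref{real} gives $Lt=m_*u+o(1)$. Therefore
\begin{equation}\label{surcharge}
m(v)-t\cdot v\ge c|v|/L\qquad\hbox{when }|\arg v|\ge\pi/4 .
\end{equation}
For a large constant $k$, put
$$W=\lceil10kL\rceil,\qquad\Lambda=6W\Z+i\sqrt3\,W\Z .$$
This is a sublattice of the triangular lattice.

\begin{proposition}[Renewal equation]\label{renewal}
There are $k$ and $\delta$ such that, for complex $|z|\le\delta\eps$,
\begin{equation}\label{ren}
\tau_{p+z}=U_z+V^-_z*\Big(\sum_{n\ge0}F_z^{*n}\Big)*V^+_z .
\end{equation}
Here $F_z,V_z^\pm$ vanish unless $\Re v>0$, and $F_z,V^-_z$ vanish off $\Lambda$. All four functions are holomorphic in $z$, real for real $z$, and nonnegative at $z=0$. Moreover:
\begin{itemize}
\item[(a)] $|F_z(v)|$, $\ |V_z^\pm(v)|/\pi(L)$ and $|U_z(v)|/\pi(|v|\wedge L)^2$ are at most $Ce^{-t\cdot v-c|v|/L}$.
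\item[(b)] $F_0(6W)\ge c$ and $F_0(6W+i\sqrt3W)\ge c$. Also $V_0^-(6W)+V_0^-(6W-i\sqrt3W)\ge c\pi(L)$, and $V_0^+\ge c\pi(L)$ at all sites of $[6W,12W)\times[0,\sqrt3W)$.
\end{itemize}
\end{proposition}

We first deduce the two theorems. The proposition is proved in Sections \ref{cutting}--\ref{weights}.

\subsection{Consequences of the renewal equation}

\paragraph{A random walk.}
The series $\sum_x\tau_p(x)e^{t'\cdot x}$ converges in the interior of $\cal K$ and diverges outside $\cal K$. By (\ref{ren}), (a) and (b), for $t'$ near $t$ the sum $\sum_vF_0(v)e^{t'\cdot v}$ is thus less than $1$ in the interior and at least $1$ outside. It is smooth in $t'$ with nonzero gradient. So it equals $1$ at $t$, and its gradient there is parallel to the outer normal $u$. In other words, $f_0(v)=F_0(v)e^{t\cdot v}$ is a probability distribution with mean parallel to $u$.

For complex $w$ and $s\in\mathbb C^2$, put
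$$\hat f(w,s)=\sum_vF_{\eps w}(v)\,e^{(t+s/L)\cdot v}.$$
By (a), this is holomorphic and uniformly bounded in a fixed polydisc. Consider the equations $\hat f=1$ and $u^\perp\cdot\nabla_s\hat f=0$, which hold at the origin. Their Jacobian in $s$ at that point is triangular in the basis $(u,u^\perp)$. Its diagonal entries are $\sum f_0(v)\,v\cdot u/L$ and $\sum f_0(v)(v\cdot u^\perp/L)^2$. Both are at least $c$, the second because of (b).

The implicit function theorem therefore gives a holomorphic solution $s(w)=O(|w|)$ in a disc of fixed radius. It is real for real $w$. Put $t(w)=t+s(w)/L$ and $f_w(v)=F_{\eps w}(v)e^{t(w)\cdot v}$. Then
\begin{equation}\label{fw}
\sum_vf_w(v)=1,\qquad\sum_v(v\cdot u^\perp)f_w(v)=0,\qquad|f_w(v)-f_0(v)|\le C|w|e^{-c|v|/L}.
\end{equation}

\paragraph{Its Green function.}
Write $(n,j)$ for the point $6Wn+i\sqrt3Wj$, and let $\mu\in\R$ be the slope of $u$ in these coordinates. Set
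$$g_w=\sum_{l\ge0}f_w^{*l},\qquad\varphi_w(y,\vartheta)=\sum_{n,j}f_w(n,j)\,y^ne^{ij\vartheta}.$$
We have $\partial_y\varphi_0(1,0)\ge1$. For $|y|\le1$, (b) gives $\Re(1-\varphi_0)\ge c\,\Re(2-y-ye^{i\vartheta})$. So $|1-\varphi_0|$ is bounded below there, outside any fixed neighbourhood of $(1,0)$.

By (\ref{fw}) and the exponential tails, the following then holds for a small fixed $\vartheta_0$ and all small $|w|$. If $|\vartheta|\le\vartheta_0$, then $1-\varphi_w(\cdot,\vartheta)$ has exactly one zero $y_w(\vartheta)$ in a fixed disc of radius larger than $1$. It is simple, and $|1-\varphi_w|\ge c$ on the boundary of the disc. For the other $\vartheta$, $|1-\varphi_w|\ge c$ on a whole disc of fixed radius larger than $1$. The residue theorem gives
$$\sum_jg_w(n,j)e^{ij\vartheta}=1_{|\vartheta|\le\vartheta_0}\,b_w(\vartheta)\,y_w(\vartheta)^{-n}+O(e^{-cn}),$$
where $b_w=1/(y\,\partial_y\varphi_w)$, evaluated at $y_w$. By (\ref{fw}),
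$$\log y_w(\vartheta)=-i\mu\vartheta+\tfrac12\sigma_w\vartheta^2+O(|\vartheta|^3),\qquad\sigma_w=\frac{\sum(j-\mu n)^2f_w(n,j)}{\sum nf_w(n,j)} .$$
The linear term is purely imaginary even for complex $w$, and $\Re\sigma_w\ge c$. Fourier inversion now shows that $g_w$ is uniformly bounded and that, for $n\ge1$,
$$g_w(n,j)=\frac{b_w(0)}{\sqrt{2\pi\sigma_wn}}+O\Big(\frac{1+|j-\mu n|}{n}\Big).$$

Insert this in (\ref{ren}) and use (a). For $|x|\ge L$ with $x$ within $10W$ of $\R_+u$, we obtain
\begin{equation}\label{asym}
\frac{\tau_{p+\eps w}(x)\,e^{t(w)\cdot x}}{\pi(L)^2}\Big(\frac{|x|}L\Big)^{1/2}=A_p(w,u,x\bmod\Lambda)+O\big((L/|x|)^{1/2}\big),
\end{equation}
where
$$A_p=\Big(\frac{6W}{L\,\Re u}\Big)^{1/2}\frac{b_w(0)}{\sqrt{2\pi\sigma_w}}\;\sum_{v\in\Lambda}\frac{V^-_{\eps w}(v)e^{t(w)\cdot v}}{\pi(L)}\sum_{v\in x+\Lambda}\frac{V^+_{\eps w}(v)e^{t(w)\cdot v}}{\pi(L)} .$$
This amplitude is holomorphic and bounded in $w$, and at least $c$ at $w=0$ by (b). Hence it does not vanish in a disc of fixed radius. For real $w$ in that disc, (\ref{asym}) shows that
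$$m_{p+\eps w}(u)=t(w)\cdot u .$$
The right side is holomorphic and bounded by $C/L$. Together with Lemmas \ref{real} and \ref{dual}, this proves Theorem \ref{main}(iv). Uniformity in $u$ follows by applying Vitali's theorem along arbitrary sequences of directions.

\paragraph{The amplitude.}
Put $h(s)=G_-(s)s^{1/2}e^{m_*s}$. Apply (\ref{asym}), with $w=0$, to two sites that differ by a multiple of $v\in\{6W,\,6W+i\sqrt3W\}$, taking $u=v/|v|$. Letting $p\to1/2$ gives
$$|h(s+n\omega)-h(s)|\le Cs^{-1/2}\qquad(s>1,\ n\in\mathbb N)$$
for $\omega=60k$ and for $\omega=10\sqrt{39}\,k$. These periods are incommensurable and $h$ is continuous. Hence $|h(s')-h(s)|\le Cs^{-1/2}$ for all $s'\ge s>1$, and $h$ has a limit $h_\infty$.

Now take any sequence $p\to1/2$, with any directions and any classes modulo $\Lambda$. For each large $s$, the class contains a site within $10W$ of the ray with $|x|/L=s+O(1)$. By (\ref{asym}) and Lemma \ref{real}, every limit point of $A_p(0,\cdot,\cdot)$ is $h_\infty+O(s^{-1/2})$. So $A_p(0,\cdot,\cdot)\to h_\infty>0$ uniformly. This proves Theorem \ref{oz} for real $\zeta$.

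Finally, write $p'=p+\eps w$ and consider
$$w\mapsto\tau_{p'}(x)\,m_{p'}(x)^{1/2}\,e^{m_{p'}(x)}\,\theta(1-p')^{-2}.$$
By (\ref{asym}) and Theorem \ref{main}, these functions are holomorphic and uniformly bounded in a fixed disc, for $|x|\ge L$. As $p\to1/2$ and $|x|/L\to\infty$, they tend to the same constant for all real $w$. Vitali's theorem completes the proof of Theorem \ref{oz}.

\subsection{Cutting a cluster}\label{cutting}

Microscopic bottlenecks become rare as $p\to1/2$, so we cut clusters along regions of width $W$ instead. RSW estimates show that the weight of such a junction factorises up to a constant. An auxiliary coin toss then makes the factorisation exact. This is the splitting device of Markov chain theory; a related device appears in \cite{OV}.

The {\em column} of a site $v$ is $\lfloor\Re v\rfloor$. It changes by at most one along an edge. The {\em slab} $\Sigma_j$ consists of the columns in $[6Wj,6W(j+1))$. Inside a slab $\Sigma$, number the columns from $0$, and let $\Sigma^-$ and $\Sigma^+$ be its left and right thirds.

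The slab is {\em good} for a finite connected set $\Gamma$ if two conditions hold.
\begin{itemize}
\item[(G1)] Exactly one component $\alpha$ of $\Gamma\cap\Sigma^-$ crosses $\Sigma^-$ from left to right, and exactly one component $\beta$ of $\Gamma\cap\Sigma^+$ crosses $\Sigma^+$.
\end{itemize}
The {\em contacts} are the sites of $\alpha$ in the last column of $\Sigma^-$ and the sites of $\beta$ in the first column of $\Sigma^+$. The {\em anchor} is the highest point of $\Lambda\cap\Sigma$ that is not above the lowest contact of $\alpha$. Let $\Delta$ be the rectangle formed by the sites in columns $W$ to $5W$ whose height is within $10W$ of that of the anchor.
\begin{itemize}
\item[(G2)] All contacts lie in $\Delta$, and a path of $\Gamma\cap\Delta$ joins $\alpha$ to $\beta$.
\end{itemize}
These conditions involve only $\Gamma\cap\Sigma$.

Suppose that $\Sigma$ is good. Let $H^-$ and $H^+$ be the half-planes to the left and right of its middle third. Let $\Gamma^\pm$ be the components of $\Gamma\cap H^\pm$ that contain $\alpha$ and $\beta$. Call $\Gamma\setminus(\Gamma^-\cup\Gamma^+)$ the {\em joint}.

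Every component of $\Gamma\cap H^\pm$ touches the middle third. So by (G1), the joint lies in $\Sigma$ and avoids its two extreme columns. Also by (G1), the only sites of $\Gamma^\pm$ adjacent to the middle third are contacts.

Condition on $\Gamma^\pm$ being blue clusters of $H^\pm$. This fixes the colours of some sites and leaves the others independent. Define three conditional probabilities:
\begin{itemize}
\item $\kappa$, that $\alpha\lr\beta$ in $\Delta$ and the resulting cluster has no new site in the extreme columns of $\Sigma$;
\item $h^-$, that $\alpha$ is connected in $\Delta$ to column $3W-1$;
\item $h^+$, that $\beta$ is connected in $\Delta$ to column $3W$.
\end{itemize}
Thus $\kappa$ is the total conditional weight of the joints that make $\Sigma$ good with the given $\Gamma^\pm$. Given the anchor, $h^-$ depends only on $\Gamma^-$ and $h^+$ only on $\Gamma^+$. These definitions make sense for any finite connected sets $\Gamma^\pm\subset H^\pm$ that satisfy (G1) and have their contacts in $\Delta$.

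\begin{lemma}\label{split}
For large $k$, there is $\rho=\rho(k)\in(0,1)$ such that $\rho\,h^-h^+\le\kappa\le h^-h^+$.
\end{lemma}

\begin{proof}
The events defining $h^-$ and $h^+$ are independent, and both are necessary. This gives the upper bound.

For the lower bound, require in addition three blue crossings inside $\Delta$: vertical crossings in the columns $[2W,3W)$ and in the columns $[3W,4W)$, and a horizontal crossing of the middle third. Together, these five events connect $\alpha$ to $\beta$ in $\Delta$. By RSW and the Harris inequality, they occur with probability at least $2\rho h^-h^+$ for some $\rho(k)>0$.

The contacts lie in $\Delta$. So a new site in an extreme column requires a blue path of unconditioned sites, outside $\Delta$, from a neighbour of $\Delta$ to that column. This event is independent of $\Delta$. By (F3), its probability is at most $Cke^{-ck}\le1/2$.
\end{proof}

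Put $q_\Sigma=\rho h^-h^+/\kappa\in[\rho,1]$. It depends only on $\Gamma$ in $\Sigma$ and in the two bordering columns. In particular, it does not change when the joint of another slab is altered or removed.

\paragraph{The renewal equation.}
Let $f=1_{0\lr x}$. Since $\nabla_Sf$ does not depend on the colours in $S$, we may condition $S$ to be blue. Proposition \ref{taylor} then gives the absolutely convergent expansion
\begin{equation}\label{exp}
\tau_{p+z}(x)=\sum_{\Gamma\ni0,x}\ \sum_{S\subset\Gamma}\Prob_p[\Gamma\hbox{ is a blue cluster}]\,(z/p)^{|S|}D(\Gamma,S),
\end{equation}
where
$$D(\Gamma,S)=\sum_{T\subset S}(-1)^{|T|}\,1\{\hbox{the two terminals are joined in }\Gamma\setminus T\}$$
and the terminals are $0$ and $x$.

Call a slab {\em eligible} if it is good, avoids $S$, and has $0$ to its left and $x$ to its right. Select each eligible slab independently with probability $q_\Sigma$. In other words, expand $1=\prod(q_\Sigma+(1-q_\Sigma))$ in each term of (\ref{exp}).

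At a selected slab, $0$ is joined to $x$ in $\Gamma\setminus T$ if and only if $0$ is joined to a contact in $\Gamma^-\setminus T$ and $x$ is joined to a contact in $\Gamma^+\setminus T$. The reason is that all contacts are joined to one another inside $\Sigma$, which avoids $T$. So $D$ is a product of a left factor and a right factor, and does not depend on the joint. Summing over the joint gives $\kappa q_\Sigma=\rho h^-h^+$, which also factorises.

Do this at the selected slabs from left to right. What remains is a sequence of {\em pieces}. Each piece is a cluster of a half-plane or of a strip between two selected middle thirds. It carries a subset $S$ that avoids the selected slabs. At each selected end it satisfies its half of (G1) and has its contacts in $\Delta$. Its terminals are its sets of contacts, or $0$, or $x$. Its weight is the product of:
\begin{itemize}
\item the probability that it is a blue cluster of its region;
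\item $(z/p)^{|S|}D$;
\item a factor $1-q_\Sigma$ for each eligible slab between its ends;
\item $h^+$ if its left end is selected, and $\rho h^-$ if its right end is selected.
\end{itemize}

Consecutive pieces interact only through their common anchor, and the construction is invariant under $\Lambda$. Let $F_z(v)$ be the total weight of the pieces from anchor $0$ to anchor $v$. Let $V_z^-(v)$ be that of the pieces from the site $0$ to anchor $v$, and $V_z^+(v)$ that of the pieces from anchor $0$ to the site $v$. Let $U_z$ collect the terms with no selected slab. This gives (\ref{ren}).

\subsection{The mass gap}

Fix cells $Q,Q'$, and let $x$ now denote the vector from the centre of $Q$ to that of $Q'$. Given a finite set $X$ of cells, call a finite connected set $\Gamma$ {\em admissible} if it meets $Q$, $Q'$ and every cell of $X$, and is blue outside $\hat X$. It need not be a whole cluster.

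Let $g(\Gamma,X)$ be the number of good slabs that avoid $\hat X$ and have $Q$ to their left and $Q'$ to their right. Put
$$\Phi_X=\sup_{\Gamma\ \mathrm{admissible}}(1-\rho)^{g(\Gamma,X)},$$
with $\sup\emptyset=0$. This is an increasing function of the colours outside $\hat X$.

\begin{lemma}\label{gap}
If $k$ is large, then for some $\delta,c,C$ depending on $k$,
$$\sum_X\delta^{|X|}\,\E_p[\Phi_X]\le Ce^{-t\cdot x-c|x|/L}.$$
\end{lemma}

\begin{proof}
We adapt the skeleton method of \cite{CI} to the scale $L$ and to the presence of $X$. Until the last step, constants do not depend on $k$.

\medskip\noindent{\em Large sets.}
An admissible set that meets $N$ cells implies $H_Q(X,N)$. Let $N_0=C_0(1+|x|/L)$. By Lemma \ref{peierls}, the sets that meet more than $N_0$ cells contribute at most $Ce^{-N_0/2}$. For large $C_0$ this is at most $Ce^{-2m(x)}$, which suffices. From now on, admissible sets meet at most $N_0$ cells, and $\Phi'_X$ denotes the corresponding supremum.

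\medskip\noindent{\em Skeletons.}
Take a self-avoiding path in $\Gamma$ from $Q$ to $Q'$. When it first meets the block of a cell of $X$, delete everything up to its last visit to that block, and continue in the same way. We are left with at most $|X|+1$ disjoint blue {\em retained paths} outside $\hat X$, and at most $|X|$ jumps of length at most $5L$.

Let $r=\lambda L$, with $\lambda$ large. Cut each retained path whenever it reaches distance $r$ from the previous cut. This gives a chain of steps from $Q$ to $Q'$, each of length at most $r+1$. We call their endpoints {\em checkpoints}. The jumps and the incomplete last steps of the retained paths are {\em short}; their number is $n_s\le2|X|+1$. Any other step is {\em forward} if its displacement has argument in $[-\pi/4,\pi/4]$, and {\em backward} otherwise. Let $n_f$ and $n_b$ be their numbers. Comparing real parts gives
\begin{equation}\label{nf}
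n_f\le2(|x|/r+n_b+n_s+1).
\end{equation}

A {\em branch} is a path of $\Gamma\setminus\hat X$ that avoids the retained paths and has endpoints at distance at least $r$. Let ${\cal E}_\lambda(b)$ be the event that some admissible set has a skeleton and $n'$ disjoint branches with $n_b+n'\ge b$. We claim that for all large $\lambda$, with constants independent of $\lambda$,
\begin{equation}\label{skel}
\Prob_p[{\cal E}_\lambda(b)]\le\exp\Big\{-t\cdot x+C\,\frac{\log\lambda}{\lambda}\,\frac{|x|}{L}-c\lambda b+C\lambda(|X|+1)\Big\}.
\end{equation}

To prove it, record the types of the steps, the cells of the checkpoints, and the cells where the branches start. By (\ref{count}) with $\eta=1/\lambda$, there are at most $e^{N_0/\lambda}(C\lambda^2)^{n_f+n_b+n_s+n'}$ records. The forward steps, backward steps and branches are disjoint blue paths, once the last site of each step is dropped. So BK applies.

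Let $v$ be the displacement between the cells of a step. By (\ref{cell}) and (\ref{surcharge}), a forward step costs $Ce^{-t\cdot v}$ and a backward step costs $Ce^{-t\cdot v-c\lambda}$. For a short step we use $1\le e^{-t\cdot v+C\lambda}$. A branch costs $Ce^{-c\lambda}$ by (F3). The vectors $v$ add up to $x$. Summing first over $n_f$, using (\ref{nf}), and then over $n_s$, $n_b$ and $n'$, gives (\ref{skel}).

\medskip\noindent{\em Regular slabs are good.}
Take $\lambda=k$, so that $r\le W/10$. Call a slab between $Q$ and $Q'$ {\em regular} if it avoids $\hat X$, contains no branch, and all steps that start within $2r$ of it are forward.

The skeleton cannot come back to a regular slab after leaving it. So the checkpoints in the slab are consecutive, their real parts increase, and their heights differ by at most $6W$. Let $v\in\Gamma$ lie in columns $W$ to $5W$. A path of $\Gamma$ from $v$, stopped at distance $r$, is not a branch, and so it meets a retained path. Hence $v$ is joined in $\Gamma\cap B(v,4r)$ to a checkpoint within $3r$ of $v$.

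This has two consequences. First, any two sites of $\Gamma$ in column $W$ are joined in $\Gamma$ within $5r$ of that column, by following the skeleton. The same holds for column $5W$. This proves (G1), and shows that $\alpha$ and $\beta$ contain all the sites of $\Gamma$ in these two columns. Second, the heights of the sites of $\Gamma$ in columns $W$ to $5W$ differ by at most $7W$. So these sites all lie in $\Delta$, and (G2) follows.

\medskip\noindent{\em Conclusion.}
We claim that if $g(\Gamma,X)\le|x|/24W$, then ${\cal E}_k(b)$ holds with
$$b=c\,\frac{|x|}{kL}-C(|X|+1).$$
If $|\arg x|\le\pi/3$, there are at least $|x|/12W-3$ slabs between $Q$ and $Q'$. So at least $|x|/24W-3$ of them are not regular. A cell of $X$, a short step or a backward step accounts for at most two of these. The others contain disjoint branches. If $|\arg x|>\pi/3$, then $x$ is at distance at least $|x|\sin(\pi/12)$ from the cone of forward steps. So $n_b+n_s\ge c|x|/r-C$. The claim holds in both cases.

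Therefore, for every large $\lambda$,
$$\E_p[\Phi'_X]\le\Prob_p[{\cal E}_k(b)]+(1-\rho)^{|x|/24W}\,\Prob_p[{\cal E}_\lambda(0)].$$
In the first term, (\ref{skel}) gains $c|x|/L$ and loses $Ck^{-1}(\log k)|x|/L$. Fix $k$ so large that the gain dominates. This fixes $\rho$. Then choose $\lambda$ so large that the factor $(1-\rho)^{|x|/24W}$ dominates the loss in the second term. We obtain
$$\E_p[\Phi'_X]\le C_1^{|X|+1}e^{-t\cdot x-c_1|x|/L}.$$
It remains to sum over $X$. Use (\ref{count}) with $N=N_0$ and $\eta=c_1/2C_0$, and take $\delta$ small.
\end{proof}

\subsection{Weights of the pieces}\label{weights}

\paragraph{Proof of Proposition \ref{renewal}(a).}
Consider a piece $(\Gamma,S)$, or a term of $U_z(v)$ with $v\neq0$. Let $M$ consist of those of its terminals that are the prescribed sites, and let $X=X(S\cup M)$. Choose cells $Q,Q'$ that meet the two terminals. For a given displacement $v$ there are boundedly many choices, and the centres differ by $v+O(W)$. The modulus of the weight is at most
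$$(2|z|)^{|S|}\,1_{D\ne0}\,(1-\rho)^{g(\Gamma,X)}\ \Prob_p[\Gamma\hbox{ is a cluster of its region once $S$ is made blue}].$$

On this last event $\Gamma$ is admissible. If $D\neq0$, then $E_M(S)$ also holds. Indeed, for each $y\in S\setminus M$ there is $T\subset S$ such that the terminals are joined in $\Gamma\setminus T$, but only through $y$. The annuli around $y$ lie inside the region, because $S$ avoids the selected slabs. The two halves of a connecting path cross these annuli. They cannot be joined by a blue path inside an annulus that avoids $S$, since such a path would belong to $\Gamma\setminus T$. The arms from $M$ are provided by $\Gamma$ itself.

If $X\ne\emptyset$, at most one cluster contains $S\cup M$. By independence, the sum over $\Gamma$ is then at most $(2|z|)^{|S|}\,\Prob_p[E_M(S)]\,\E_p[\Phi_X]$.

If $X=\emptyset$, several clusters may contribute. Suppose that $j$ of them have $(1-\rho)^g>s$. Then $\{\Phi_\emptyset>s\}$ and $j-1$ connections from $Q$ to $Q'$ occur disjointly. These cells are at distance at least $3W$, so $\Prob_p[Q\lr Q']\le1/2$. By BK and integration over $s$, the sum over $\Gamma$ is at most $2\E_p[\Phi_\emptyset]$.

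Now sum over $S$ with Lemma \ref{local}, and over $X$ with Lemma \ref{gap}. This proves (a), and also the absolute convergence of the four power series in $z$.

\paragraph{Proof of Proposition \ref{renewal}(b).}
Let $v$ be $6W$ or $6W+i\sqrt3W$. Consider the segment from $a=3W+i\sqrt3W/2$ to $a+v$. Let $\cal A$ be the event that there are blue circuits in annuli of radii $L$ and $2L$, centred at points spaced $3L/2$ apart that cover the segment. Consecutive circuits meet, and $\Prob_p[{\cal A}]\ge c(k)$ by RSW.

Let $\cal B$ be the event that a blue path starts within $3L$ of the segment and travels a distance $W/10$. For large $k$, (F3) gives $\Prob_p[{\cal B}]\le1/2$. By BK, with probability at least $\Prob_p[{\cal A}]/2$, the event $\cal A$ occurs but the disjoint occurrence ${\cal A}\circ{\cal B}$ does not.

In that case, every blue site connected to the chain of circuits is joined to it by a path of diameter at most $W/4$. Consider the cluster of the strip that contains the central part of the chain. As for regular slabs, it satisfies (G1) at both ends and has its contacts in the rectangles $\Delta$. Its right anchor is $v$. So it is a piece from $0$ to $v$.

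The chain also realises the two events that define $h^+$ and $h^-$, and these are independent given the piece. No slab lies between the two ends, so there is no factor $1-q_\Sigma$. Hence $F_0(v)\ge\rho\,\Prob_p[{\cal A}]/2$.

For $V_0^-$, use the horizontal segment from $0$ to the middle of $\Sigma_1$. For $V_0^+(v)$, use the horizontal segment from the middle of $\Sigma_0$ to $v$. In both cases, centre one annulus at the marked site, and include in $\cal A$ a blue arm from that site to distance $2L$. Then $\Prob_p[{\cal A}]\ge c\pi(L)$, and the same argument applies. This completes the proof of Proposition \ref{renewal}, and so of Theorems \ref{main} and \ref{oz}. \qed

\section{Some open questions}

We end with a few problems that our arguments do not settle.

\begin{enumerate}
\item Find the largest possible angle $\phi_0$. Our proof gives no useful value. Note that $\Re\,\zeta^{4/3}$, which governs the exponential decay in Theorem \ref{oz}, changes sign at $|\arg\zeta|=3\pi/8$.

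\item Prove the analogue of Theorem \ref{oz} for $p>1/2$. In view of the result of \cite{CIL} for fixed $p$, the power $-1/2$ should become $-2$.

\item Determine the true order of the corrections in Theorem \ref{main}.

\item Is $\theta$ concave on all of $[1/2,1]$?
\end{enumerate}

\end{document}
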